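\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\usepackage{tikz}

\newcommand{\I}{\mathbf I}
\newcommand{\HH}{\mathbf H}
\newcommand{\cx}{\mathbf c}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\renewcommand{\phi}{\varphi}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\title{\bf Secret sharing on random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We determine, up to a factor of $\log\log n$, the information ratio of a
typical graph on $n$ vertices. It is $\Omega(\log n/\log\log n)$ and $O(\log
n)$. The main result is the lower bound, which holds for all perfect schemes,
linear or not, and for secrets of any length. Published results gave only
$\Omega(\log\log n)$. The bound comes from a statement about coalitions of
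limited size. Protecting the secret against the independent sets with at most
$t$ vertices can force the average share to be $\Omega(t/\log t)$ times as
long as the secret, while ratio $O(t)$ suffices for every graph. In
particular, the overhead of roughly $t$ in the known constructions of
$t$-robust conditional disclosure of secrets cannot be avoided. The proof
applies the entropy method to a complete bipartite graph built by repeated
doubling. We show that the mutual information of its two sides nearly
quadruples in each step, unless the shares are large.
\end{abstract}

\section{Introduction}\label{sec:intro}

\subsection{Motivation and notions}

In a {\em secret sharing scheme} a dealer hands out shares of a secret so
that certain groups of participants can recover it and the other groups learn
nothing. A graph $G=(V,E)$ describes such a task. The participants are the
vertices, the two ends of any edge should recover the secret, and independent
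sets should learn nothing. We will also need the relaxed version in which only
the small independent sets are considered.

\begin{definition}\label{def:scheme}
A {\em $t$-private scheme} on $G$ consists of jointly distributed random
variables with finite range, the secret $\xi_s$ (which is not constant) and
the shares $\xi_v$ for $v\in V$, such that
\begin{itemize}
\item[(i)] for every edge $uv$, the pair $(\xi_u,\xi_v)$ determines $\xi_s$;
\item[(ii)] for every independent set $A$ with $|A|\le t$, the collection
$\xi_A=(\xi_v:v\in A)$ is independent of $\xi_s$.
\end{itemize}
The scheme is {\em perfect} if (ii) holds for independent sets of all sizes.
\end{definition}

The cost of a scheme is the size of the shares in units of the secret. Sizes
are measured by the Shannon entropy $\HH$, and all logarithms are in base 2.

\begin{definition}
The {\em information ratio} of a scheme is $\max_v\HH(\xi_v)/\HH(\xi_s)$. Its
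infimum over the perfect schemes on $G$ is the {\em complexity} $\cx(G)$, and
its infimum over the $t$-private schemes is $\cx_t(G)$.
\end{definition}

Clearly $\cx_t(G)\le\cx(G)$, with equality when the independence number
$\alpha(G)$ is at most $t$. We study two questions. How large is $\cx(G)$ for
a typical graph? How fast can $\cx_t(G)$ grow with $t$? They are closely
related, because a typical graph has only small independent sets. As usual, a
property holds for {\em almost all} graphs if the fraction of graphs on $n$
labeled vertices having it tends to 1.

\subsection{Related works}

General background can be found in the survey \cite{beimel}. For arbitrary
access structures on $n$ participants, Csirmaz's lower bound $\Omega(n/\log
n)$ \cite{size} was recently raised to $\Omega(n)$ by Williamson
\cite{williamson}. Every graph on $n$ vertices has complexity $O(n/\log n)$
\cite{ep}. Lower bounds of order $\log n$ were proved for special, recursively
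built graphs, namely van Dijk's family \cite{dijk,bssv} and the hypercube
\cite{cube}. Csirmaz and Ligeti \cite{girth} extended van Dijk's family so
that it contains graphs of any girth. They assemble a graph level by level
from copies of a smaller one, and split the entropy into mutual information
terms, one for each merging of copies.

Typical graphs were studied by Beimel and Farr\`as \cite{bf}. They showed that
almost all graphs have schemes with shares of size $n^{o(1)}$, and that for
long secrets the information ratio is polylogarithmic. Their tool is {\em
$t$-robust conditional disclosure of secrets} (CDS), the two-server
counterpart of $t$-private schemes. It was introduced by Applebaum, Beimel,
Nir and Peter \cite{abnp}, who used it to improve the upper bound for general
access structures. Ordinary CDS \cite{gikm} has constant information ratio for
every predicate, by a theorem of Applebaum and Arkis \cite{aa}. The
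transformation in \cite{abnp} makes a protocol $t$-robust at the price of a
factor $t$, times logarithmic terms.

These upper bounds were far from being matched. Almost all graphs contain an
induced hypercube on $\Theta(\log n)$ vertices, so their complexity is
$\Omega(\log\log n)$. Similarly, a hypercube with at most $t$ vertices shows
that $\cx_t$ can be $\Omega(\log t)$. We know of no better published lower
bound for either question that applies to all schemes. It thus remained
possible that robustness, and with it secret sharing on a typical graph, is
exponentially cheaper than the known constructions suggest.

We rule this out by proving the following.
\begin{itemize}
\item For $t\ge4$, every graph which looks random on sets of $t$ vertices has
$\cx_t(G)\ge t/(10+3\log t)$. Paley graphs are explicit examples.
\item Every graph has $\cx_t(G)\le 36t+1$.
\item Almost all graphs satisfy
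$(\frac13-o(1))\log n/\log\log n\le\cx(G)\le 72\log n+1$.
\end{itemize}
The first two statements hold for $t$-robust CDS as well.

The proof of the lower bound resembles the level by level decomposition of \cite{girth}.
There the copies are joined by 1-factors, and the information between them is
bounded from below. We merge copies on both sides of a complete
bipartite graph. The copies being merged now have no edges between them, and
we bound their mutual information from {\em above}. This is possible because,
in a random graph, the two copies cannot be told apart from any other piece of
a long random independent set. The information between the two sides then
grows like the number of edges, which small shares cannot accommodate.

\subsection{Organization}

Section \ref{sec:method} recalls the entropy method in the form we use, and
Section \ref{sec:lemmas} collects three elementary lemmas. In Section
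\ref{sec:generic} we define generic graphs and prove the lower bound for them.
Section \ref{sec:upper} deals with robust CDS, gives the upper bound, and
combines the two bounds for almost all graphs. It does not use the entropy
method, apart from quoting the lower bound at the end. Section
\ref{sec:conclusion} discusses what remains open.

\section{The entropy method}\label{sec:method}

The method goes back to \cite{cdgv}, see also \cite{size}. A {\em polymatroid}
on a finite set is a real function $g$ on its subsets which is monotone,
submodular, and has $g(\emptyset)=0$. We write unions by juxtaposition, identify
an element with its singleton, and put
$$
 \I_g(A;B\,|\,C)=g(AC)+g(BC)-g(C)-g(ABC).
$$
The subscript is dropped when there is no danger of confusion. For a
polymatroid we have
\begin{equation}\label{eq:basic}
 0\le\I(A;B\,|\,C)\le g(A)\le\sum_{v\in A}g(v).
\end{equation}
It is standard that a function with $g(\emptyset)=0$ is a polymatroid as soon
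as $g(uC)\ge g(C)$ and $\I(u;v\,|\,C)\ge0$ hold for all $C$ and all distinct
elements $u,v\notin C$.

To a scheme on $G$ we attach the two functions
$$
 f(A)=\frac{\HH(\xi_A)}{\HH(\xi_s)},\qquad
 g(A)=\frac{\HH(\xi_A\,|\,\xi_s)}{\HH(\xi_s)} .
$$
By the Shannon inequalities both are polymatroids on $V$, and $g\le f$. We work
with $g$, as a lower bound on $g(v)$ is also a lower bound on the relative size
of the share of $v$.

\section{Some general lemmas}\label{sec:lemmas}

The following well-known observation is the only place where the lower bound
uses the defining properties of a scheme.

\begin{lemma}\label{lemma:edge}
Let $g$ come from a $t$-private scheme, and let $uv$ be an edge. If $uC$ and
$vC$ are independent sets of size at most $t$, then $\I_g(u;v\,|\,C)\ge1$.
\end{lemma}
\begin{proof}
On $C$, $uC$ and $vC$ the functions $g$ and $f$ agree, as the shares of each of
these sets are independent of the secret. The shares of $uvC$ determine the
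secret, so $g(uvC)=f(uvC)-1$. Hence $\I_g(u;v\,|\,C)=\I_f(u;v\,|\,C)+1\ge1$.
\end{proof}

When two sets are merged, the information they have on a third one adds up,
except for what they have in common.

\begin{lemma}\label{lemma:merge}
In every polymatroid,
$$
 \I(AA';B\,|\,S)\ge\I(A;B\,|\,S)+\I(A';B\,|\,S)-\I(A;A'\,|\,S).
$$
\end{lemma}
\begin{proof}
Expanding the definitions, the left side exceeds the right side by exactly
$\I(A;A'\,|\,BS)$.
\end{proof}

The last lemma will bound the subtracted term on average.

\begin{lemma}\label{lemma:telescope}
Let $h(0),\dots,h(t)$ be real numbers with $0\le h(j+1)-h(j)\le\kappa$ for all
$j<t$, and put $\mu_j(a)=2h(j+a)-h(j)-h(j+2a)$. If $a,J\ge1$ and $J-1+2a\le t$,
then
$$
 \sum_{j=0}^{J-1}\mu_j(a)\le a^2\kappa .
$$
\end{lemma}
\begin{proof}
Let $D(j)=h(j+a)-h(j)$, so that $0\le D(j)\le a\kappa$ and
$\mu_j(a)=D(j)-D(j+a)$. The sum telescopes to
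$\sum_{j=0}^{a-1}D(j)-\sum_{j=J}^{J+a-1}D(j)$, which is at most $a\cdot
a\kappa$.
\end{proof}

\section{Generic graphs}\label{sec:generic}

\begin{definition}
Let $\delta=1/(32t^2)$. A graph on $n$ vertices is {\em $t$-generic} if the
following holds for all disjoint vertex sets $U$, $W$ with $m=|U|+|W|<t$. The
number of vertices outside $UW$ which are adjacent to every vertex of $U$ and
to no vertex of $W$ lies between $(1-\delta)2^{-m}n$ and $(1+\delta)2^{-m}n$.
\end{definition}

A $t$-generic graph is $t'$-generic for every $t'\le t$.

\begin{claim}\label{claim:generic}
Almost all graphs on $n$ vertices are $t$-generic for $t=\lfloor\log
n-7\log\log n\rfloor$. The Paley graph of prime order $q\equiv1\pmod4$ is
$t$-generic whenever $32t^32^t\le\sqrt q$.
\end{claim}
\begin{proof}
In a uniformly random graph the count belonging to a fixed pair $U$, $W$ is
binomial with mean $\lambda=(n-m)2^{-m}\ge n2^{-t}\ge\log^7n$. By Chernoff's
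bound it deviates from $\lambda$ by more than $\delta\lambda/2$ with
probability at most $2e^{-\delta^2\lambda/12}=e^{-\Omega(\log^3n)}$. There are
at most $(2n)^t=e^{O(\log^2n)}$ pairs, and $m/n\le\delta/4$ for large $n$. The
first statement follows from the union bound.

In the Paley graph the count differs from $2^{-m}q$ by at most $m\sqrt q$, see
\cite{bt}. Under our assumption $m\sqrt q\le\delta2^{-m}q$ for all $m<t$.
\end{proof}

Our main theorem bounds the average share, and hence also the largest one.

\begin{theorem}\label{thm:main}
Let $t\ge4$, and let $G$ be a $t$-generic graph on $n$ vertices. Every
$t$-private scheme on $G$ satisfies
$$
 \frac1n\sum_{v\in V}\frac{\HH(\xi_v)}{\HH(\xi_s)}\ge\frac t{10+3\log t}.
$$
In particular, $\cx(G)\ge\cx_t(G)\ge t/(10+3\log t)$.
\end{theorem}

We will reduce the theorem to the case when the entropy of a small vertex set
depends only on the graph it spans. A {\em $t$-profile} is a function $\Psi$
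which assigns a real number to each graph with at most $t$ vertices, takes
equal values on isomorphic graphs, and has the following two properties.
\begin{enumerate}
\item For each such graph $F$, the function $A\mapsto\Psi(F[A])$ is a
polymatroid on the vertices of $F$. Here $F[A]$ is the subgraph induced by $A$.
\item If $F$ consists of an edge $uv$ and a (possibly empty) set $C$ of
isolated vertices, then $\I(u;v\,|\,C)\ge1$ in this polymatroid.
\end{enumerate}
The value of $\Psi$ on the one-vertex graph is called its {\em weight}. The
essential step is the next lemma.

\begin{lemma}\label{lemma:main}
For $t\ge4$, every $t$-profile has weight at least $2t/(10+3\log t)$.
\end{lemma}

We postpone its proof and carry out the reduction first.

\begin{proof}[Proof of Theorem \ref{thm:main} from Lemma \ref{lemma:main}]
Let $K$ be the average in the theorem, and let $g$ be the polymatroid of the
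scheme. The average of $g(v)$ over $V$ is at most $K$. It suffices to construct
a $t$-profile of weight at most $2K$.

Let $F$ be a graph with $|F|\le t$ vertices. A {\em copy} of $F$ is an
injection $\phi$ from the vertices of $F$ to $V$ which preserves both edges and
non-edges. Copies exist because $G$ is $t$-generic. Write $\E_F$ for the average
over all copies of $F$, and define
$$
 \Phi(F)=\E_F\,g(\phi(F)).
$$
This number depends only on the isomorphism type of $F$, and it is 0 for the
graph with no vertices.

Let $u$ be a vertex of $F$. Each copy of $F-u$ extends to a copy of $F$ in
$(1\pm\delta)2^{1-|F|}n$ ways. Restricting a uniformly random copy of $F$
therefore yields each copy of $F-u$ with a probability which differs from the
uniform one by a factor between $\frac{1-\delta}{1+\delta}\ge1-4\delta$ and
$\frac{1+\delta}{1-\delta}\le1+4\delta$. Hence every non-negative function
$\psi$ of the copies of $F-u$ satisfies
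\begin{equation}\label{eq:restrict}
 \big|\,\E_F\,\psi-\E_{F-u}\,\psi\,\big|\le4\delta\,\E_{F-u}\,\psi ,
\end{equation}
where in the first term $\psi$ is applied to the restriction. Deleting all
vertices but $v$ one after the other gives
$\E_F\,g(\phi(v))\le(1+4\delta)^tK\le2K$. By (\ref{eq:basic}) it follows that
$\Phi(F)\le2tK$.

Put $\eta=32\delta tK=K/t$, and let $u$, $v$ be distinct vertices of $F$. We
apply (\ref{eq:restrict}) once in the first line below and twice in the second,
where we also use that $g$ is monotone:
\begin{align*}
 \big|\,\E_F\,g(\phi(F-u))-\Phi(F-u)\,\big|
   &\le4\delta\,\Phi(F-u)\le\eta/4,\\
 \big|\,\E_F\,g(\phi(F-u-v))-\Phi(F-u-v)\,\big|
   &\le4\delta\,\Phi(F-u)+4\delta\,\Phi(F-u-v)\le\eta/2 .
\end{align*}
Let $C$ denote the set of vertices of $F$ other than $u$ and $v$. These
estimates give
\begin{align}
 \Phi(F)-\Phi(F-u)&\ge-\eta,\label{eq:almost-mono}\\
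 \Phi(F-u)+\Phi(F-v)-\Phi(F-u-v)-\Phi(F)
   &\ge\E_F\,\I_g\big(\phi(u);\phi(v)\,|\,\phi(C)\big)-\eta .
   \label{eq:almost-sub}
\end{align}
The first estimate, and so (\ref{eq:almost-mono}), holds also when $u$ is the
only vertex of $F$. The average in (\ref{eq:almost-sub}) is always
non-negative. By Lemma \ref{lemma:edge} it is at least 1 when $uv$ is the only
edge of $F$.

To remove the errors we add a small multiple of the quadratic function used in
\cite{size}. Let $Q(m)=\sum_{i=0}^{m-1}(t-i)$. For $m\le t$ it satisfies
$Q(m)-Q(m-1)\ge1$ and $2Q(m-1)-Q(m-2)-Q(m)=1$. Thus by (\ref{eq:almost-mono})
and (\ref{eq:almost-sub}), applied to all graphs with at most $t$ vertices,
$$
 \Psi(F)=\Phi(F)+\eta\,Q(|F|)
$$
is a $t$-profile. Its weight is at most $K+\eta t=2K$.
\end{proof}

It remains to estimate the weight of a profile.

\begin{proof}[Proof of Lemma \ref{lemma:main}]
Let $\kappa$ be the weight of $\Psi$, and let $h(j)$ be the value of $\Psi$ on
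the edgeless graph with $j$ vertices. Property 1 gives $0\le
h(j+1)-h(j)\le\kappa$. We use the numbers $\mu_j(a)$ of Lemma
\ref{lemma:telescope}. If $A$, $A'$, $S$ are disjoint, $|A|=|A'|=a$, $|S|=j$,
and $AA'S$ is an independent set in some graph with at most $t$ vertices, then
\begin{equation}\label{eq:same-side}
 \I(A;A'\,|\,S)=\mu_j(a).
\end{equation}

Let $m=2^k$ be the largest power of 2 not exceeding $t/4$, and put $J=t-2m+1$.
Then
\begin{equation}\label{eq:parameters}
 m>t/8,\qquad J>t/2,\qquad k\le\log t-2 .
\end{equation}
Fix $j$ with $0\le j<J$. For $a,b\le m$ take the complete bipartite graph with
sides $A$ and $B$ of sizes $a$ and $b$, and add a set $S$ of $j$ isolated
vertices. This graph has at most $t$ vertices, so we can define
$$
 \nu_j(a,b)=\I(A;B\,|\,S).
$$
By property 2 and by (\ref{eq:basic}),
\begin{equation}\label{eq:ends}
 \nu_j(1,1)\ge1,\qquad \nu_j(m,m)\le m\kappa .
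\end{equation}

\begin{figure}[ht]\begin{center}
\begin{tikzpicture}[box/.style={draw,rounded corners,minimum size=9mm}]
\node[box] (a) at (0,1.4) {$A$};
\node[box] (aa) at (0,0) {$A'$};
\node[box] (b) at (3,1.4) {$B$};
\node[box] (bb) at (3,0) {$B'$};
\node[box,minimum width=22mm] at (6.2,0.7) {$S$};
\draw[very thick] (a)--(b) (a)--(bb) (aa)--(b) (aa)--(bb);
\end{tikzpicture}
\end{center}
\caption{One doubling step. Each box is an independent set, and thick lines
stand for complete bipartite graphs.}\label{fig:doubling}
\end{figure}

Now let $a\le m/2$, and consider the graph in Figure \ref{fig:doubling} with
$|A|=|A'|=|B|=|B'|=a$. Both $AA'S$ and $BB'S$ are independent. We first merge
$A$ with $A'$ against $B$, and then $B$ with $B'$ against $AA'$. Lemma
\ref{lemma:merge}, equation (\ref{eq:same-side}) and the invariance of $\Psi$
under isomorphism give
\begin{align*}
 \nu_j(2a,a)&\ge2\nu_j(a,a)-\mu_j(a),\\
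 \nu_j(2a,2a)&\ge2\nu_j(2a,a)-\mu_j(a)\ge4\nu_j(a,a)-3\mu_j(a).
\end{align*}
In terms of the information per edge this says
$$
 \frac{\nu_j(2a,2a)}{(2a)^2}\ge\frac{\nu_j(a,a)}{a^2}
   -\frac34\cdot\frac{\mu_j(a)}{a^2}.
$$
Chaining these inequalities for $a=1,2,4,\dots,m/2$ and using (\ref{eq:ends}),
we obtain
\begin{equation}\label{eq:fixed-j}
 \frac\kappa m\ge1-\frac34\sum_{r=0}^{k-1}\frac{\mu_j(2^r)}{4^r}.
\end{equation}

Finally, sum (\ref{eq:fixed-j}) over $j=0,\dots,J-1$. For $r<k$ we have
$J-1+2\cdot2^r\le t$, so Lemma \ref{lemma:telescope} gives
$\sum_j\mu_j(2^r)\le4^r\kappa$. Therefore $J\kappa/m\ge J-\frac34k\kappa$.
Together with (\ref{eq:parameters}) this yields
$$
 1\le\kappa\Big(\frac1m+\frac{3k}{4J}\Big)
  \le\kappa\,\frac{16+3k}{2t}\le\kappa\,\frac{10+3\log t}{2t},
$$
which is the statement of the lemma.
\end{proof}

\section{Schemes with small complexity}\label{sec:upper}

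We now show that Theorem \ref{thm:main} is within a factor $O(\log t)$ of the
truth. The construction is easiest to describe for CDS. Let $P:X\times
Y\to\{0,1\}$ be a predicate on non-empty finite sets. A {\em $(t_1,t_2)$-robust
protocol} for $P$ consists of a uniformly distributed secret and of messages
$\sigma_x$, $\tau_y$ for $x\in X$, $y\in Y$, all jointly distributed, with two
properties.
\begin{itemize}
\item If $P(x,y)=1$, then $\sigma_x$ and $\tau_y$ determine the secret.
\item Let $X_0\subseteq X$ and $Y_0\subseteq Y$ be possibly empty sets with
$|X_0|\le t_1$ and $|Y_0|\le t_2$. If $P$ vanishes on $X_0\times Y_0$, then the
messages belonging to $X_0$ and $Y_0$ are jointly independent of the secret.
\end{itemize}
We say $t$-robust instead of $(t,t)$-robust. In our constructions the secret
and the messages are vectors over a finite field $\F$, which we fix large enough
in terms of $X$, $Y$ and $t$. The protocol has {\em cost} $(p,q)$ if each
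$\sigma_x$ is at most $p$ times, and each $\tau_y$ is at most $q$ times as long
as the secret.

Let $P$ be the adjacency predicate of a graph $G$, with $X=Y=V$. Giving the pair
$(\sigma_v,\tau_v)$ to the vertex $v$ turns a $t$-robust protocol of cost
$(p,q)$ into a $t$-private scheme on $G$ with information ratio at most $p+q$.

Apart from the constants, the first lemma is the theorem of Applebaum and Arkis
\cite{aa}. We include a proof along the lines of theirs.

\begin{lemma}\label{lemma:aa}
Every predicate has a $(1,1)$-robust protocol of cost $(2,2)$.
\end{lemma}
\begin{proof}
Let $Z=\{0,1\}^Y$ and $\ell=|Z|/2$. Choose a uniformly random polynomial over
$\F$ of degree less than $2\ell$, and fix $3\ell$ distinct points. The secret is
the vector of values at the first $\ell$ points. The other values are denoted by
$z_a$ for $a\in Z$. All the $z_a$ together determine the secret, and any $\ell$
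of them are independent of it. Choose also independent uniform masks $r_a\in\F$
for $a\in Z$. Let $\pi_x\in Z$ be given by $\pi_x(y)=P(x,y)$, and put
$$
 \sigma_x=(z_a+r_{a\oplus\pi_x}:a\in Z),\qquad
 \tau_y=(z_a,\,r_a:a\in Z,\ a(y)=0).
$$
Both messages have length $2\ell$, and neither of them alone depends on the
secret.

If $P(x,y)=1$, then for each $a$ with $a(y)=1$ the mask $r_{a\oplus\pi_x}$ occurs
in $\tau_y$. Thus every $z_a$ can be computed. If $P(x,y)=0$, then the
coordinates of $\sigma_x$ with $a(y)=0$ are determined by $\tau_y$, and the other
coordinates carry distinct masks which do not occur in $\tau_y$. The two messages
then reveal only $\ell$ of the values $z_a$.
\end{proof}

Robustness is obtained by hashing, as in \cite{abnp}. We use all hash functions
at once and let each participant combine its own keys. In this way it is enough
to be alone in one's bucket half of the time, and no logarithmic factor is lost.

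\begin{lemma}\label{lemma:hash}
If $P$ has a $(t_1,1)$-robust protocol of cost $(p,q)$, then it has a
$(t_1,t)$-robust protocol of cost $(4tp,\,2q+1)$. The same holds with the roles of
$X$ and $Y$ exchanged.
\end{lemma}
\begin{proof}
Let the secret of the given protocol lie in $\F^\ell$. Let $\mathcal H$ be the set
of all maps from $Y$ to $\{1,\dots,2t\}$, and let $N=|\mathcal H|$, which is an
even number. For each $h\in\mathcal H$ and $1\le i\le2t$ take an independent
instance of the protocol, and call its secret the {\em key} $k_{h,i}$. Let $M$ be
an $(N/2)\times N$ Vandermonde matrix with distinct nodes in $\F$, so that any
$N/2$ of its columns are linearly independent. The new secret $s$ is uniform in
$(\F^\ell)^{N/2}$ and independent of the instances.

The new message of $x$ consists of its messages in all $2tN$ instances. The new
message of $y$ consists of its messages in the $N$ instances $(h,h(y))$, together
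with the vector
$$
 w_y=s+M\cdot(k_{h,h(y)}:h\in\mathcal H).
$$
The secret has length $N\ell/2$, so the cost is $(4tp,\,2q+1)$. If $P(x,y)=1$,
then the two messages determine all keys $k_{h,h(y)}$, and hence $s$.

Suppose that $P$ vanishes on $X_0\times Y_0$, where $|X_0|\le t_1$ and $|Y_0|\le
t$. Call the instance $(h,i)$ {\em safe} if $h$ maps at most one element of $Y_0$
to $i$. In a safe instance the messages held by $X_0$ and $Y_0$ are independent of
the key. Condition on $s$, on the keys of the unsafe instances, and on the messages
which $X_0$ and $Y_0$ hold in all instances. The safe keys are then still uniform
and independent.

For $y\in Y_0$, the fraction of maps $h$ for which $(h,h(y))$ is unsafe is at most
$(t-1)/(2t)$. So $w_y$ involves at least $N/2$ safe keys, and none of these occurs
in $w_{y'}$ for another $y'\in Y_0$. By the choice of $M$, the vectors $w_y$ for
$y\in Y_0$ are uniform and independent under our conditioning. Since the instances
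are independent of $s$, so is everything that $X_0$ and $Y_0$ hold.
\end{proof}

\begin{theorem}\label{thm:upper}
Every predicate has a $t$-robust protocol of cost $(16t+1,\,20t)$. Hence every graph
satisfies $\cx_t(G)\le36t+1$ and $\cx(G)\le36\,\alpha(G)+1$.
\end{theorem}
\begin{proof}
Lemmas \ref{lemma:aa} and \ref{lemma:hash} give a $(1,t)$-robust protocol of cost
$(8t,5)$. Applying Lemma \ref{lemma:hash} again, with $X$ and $Y$ exchanged, gives a
$(t,t)$-robust protocol of cost $(2\cdot8t+1,\,4t\cdot5)$.
\end{proof}

In the other direction, Theorem \ref{thm:main} carries over to CDS, whether or not
the protocol is built from a finite field.

\begin{corollary}
Let $t\ge4$, and let $P$ be the adjacency predicate of a $t$-generic graph, for
example of a Paley graph of prime order at least $(32t^32^t)^2$. In every $t$-robust
protocol for $P$, some message has entropy at least $t/(20+6\log t)$ times that of
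the secret.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:main}, some pair $(\sigma_v,\tau_v)$ has at least twice this
entropy. The example comes from Claim \ref{claim:generic}.
\end{proof}

We can now put the two bounds together.

\begin{theorem}\label{thm:almost-all}
Almost all graphs on $n$ vertices satisfy
$$
 \Big(\frac13-o(1)\Big)\frac{\log n}{\log\log n}\le\cx(G)\le72\log n+1 .
$$
The largest complexity of a graph with independence number at most $t$ is
$\Omega(t/\log t)$ and $O(t)$.
\end{theorem}
\begin{proof}
The lower bound in the display is Claim \ref{claim:generic} combined with Theorem
\ref{thm:main}. For $k=\lceil2\log n\rceil$, the expected number of independent
$k$-sets in a random graph is at most $n^k2^{-k(k-1)/2}/k!\le2^{k/2}/k!$, which
tends to 0. Thus almost all graphs have $\alpha(G)<2\log n$, and Theorem
\ref{thm:upper} gives the upper bound. For the last statement, take a typical graph
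on $n=\lfloor2^{t/2}\rfloor$ vertices for the lower bound, and use Theorem
\ref{thm:upper} for the upper bound.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

The complexity of a typical graph is $(\log n)^{1+o(1)}$, and the worst-case price
of privacy against $t$ participants is $t^{1+o(1)}$. Neither non-linear schemes nor
long secrets can lower these exponents. The lower bound uses only the Shannon
inequalities, applied to sets which span a complete bipartite graph together with
some isolated vertices.

\smallskip

We did not determine the exact order of magnitude. The factor $\log t$ lost in
Theorem \ref{thm:main} is the number of doubling steps, each of which is charged
against the same budget in (\ref{eq:fixed-j}). We do not know whether every
$t$-profile has weight $\Omega(t)$. If so, then the reduction in Section
\ref{sec:generic} would show that almost all graphs have complexity $\Theta(\log
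n)$.

\smallskip

A $t$-generic graph has exponentially many vertices in $t$, so our argument does not
improve the worst-case lower bound in terms of $n$. It would be interesting to know
how many vertices are needed for $\cx_t(G)\ge t^{1-o(1)}$. A polynomial number is not
excluded by anything proved here.

\end{document}
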